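\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\def\RR{\mathbb{R}}
\def\EE{\mathcal{E}}
\def\MM{\mathcal{M}}
\def\KK{\mathcal{K}}
\def\ee{\varepsilon}
\def\pp{\partial}
\def\jx{\langle x\rangle}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\title{Soliton resolution for the defocusing cubic Schr\"odinger equation with a trapping potential in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
\[ iu_t=-\Delta u+Vu+|u|^2u,\qquad x\in\RR^3, \]
for a class of smooth short-range potentials made of a binding well and an inverse-square barrier. The equation has a one-parameter family of nonlinear ground states. We prove that every solution with data in $H^1(\RR^3)$ is the sum of one of these ground states, a free wave, and an error which tends to zero in $H^1$. No smallness, symmetry or additional decay is required of the data.
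\end{abstract}

\section{Introduction}

Let $V:\RR^3\to\RR$ be a smooth potential which vanishes at infinity, and let $u$ solve
\begin{equation}\label{NLS}
 i\pp_tu=-\Delta u+Vu+|u|^2u,\qquad u(0)=u_0\in H^1(\RR^3).
\end{equation}
The solution is global and bounded in $H^1$, and it conserves
\[ \MM(u)=\int|u|^2,\qquad \EE(u)=\int|\nabla u|^2+V|u|^2+\tfrac12|u|^4 \]
(see \cite{Caz}). If $-\Delta+V$ has a negative eigenvalue, there are standing waves $e^{i\omega t}Q(x)$, where
\begin{equation}\label{stat}
 -\Delta Q+VQ+Q^3=-\omega Q .
\end{equation}
The soliton resolution conjecture predicts that every solution of \eqref{NLS} eventually splits into a standing wave and a free wave; see \cite{SofICM,Tao08}.

For small data much is known. With one bound state, the splitting was obtained in \cite{SW} for localized data, in \cite{GNT} for data in $H^1$, and by Koo \cite{Koo} in the presence of a magnetic field. Several bound states were treated in \cite{CM} under a Fermi golden rule hypothesis. Nakanishi \cite{Nak} allowed large energy, for radial data of small mass.

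For data of arbitrary size, the known results extract a free wave but do not identify what remains. For radial solutions in three dimensions the remainder is weakly localized \cite{Tao04,LS}. In dimensions five and higher it has compactness or localization properties \cite{Tao07,SoW}. For radial solutions of defocusing equations with a potential in dimensions eleven and higher, it approaches a compact set independent of the data \cite{Tao08}. Resolution is known for the radial energy-critical wave equation with a potential \cite{JLX}, by a method which depends on finite speed of propagation. To our knowledge, the conjecture has not been proved for \eqref{NLS} with any potential that admits standing waves, even for radial data. We prove it here for a class of such potentials, and for all data.

We build the potential from a profile $\varphi$. Write $r=|x|$ and $\jx=(1+r^2)^{1/2}$.

\begin{assumption}\label{a1} (Profile assumption)
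The function $\varphi$ is smooth, radial and positive on $\RR^3$. For some $m\ge17$ and all $j\ge0$,
\[ (r\pp_r)^j(r^m\varphi-1)=O(1/r)\qquad\text{as } r\to\infty . \]
\end{assumption}

\begin{assumption}\label{a2} (Convexity assumption)
With $y=r\varphi$, the function
\[ f_0(r)=y(r)^{-2}\int_0^ry(s)^2\,ds \]
satisfies $f_0'>0$ on $[0,\infty)$.
\end{assumption}

For $\ee>0$ we set
\begin{equation}\label{V}
 V=V_0-\ee^2\varphi^2,\qquad V_0=\frac{\Delta\varphi}{\varphi},\qquad H_0=-\Delta+V_0 .
\end{equation}
Thus $H_0\varphi=0$, and $-\Delta+V$ has a negative eigenvalue. At infinity,
\begin{equation}\label{tail}
 V=c\,r^{-2}+O(r^{-3}),\qquad \nabla V=O(r^{-3}),\qquad c=m(m-1)>256 .
\end{equation}

\begin{remark}
Both assumptions hold for $\varphi=\jx^{-m}$, $m\ge17$, which gives
\[ V(x)=\frac{m\big((m-1)|x|^2-3\big)}{(1+|x|^2)^2}-\frac{\ee^2}{(1+|x|^2)^{m}} . \]
Indeed, $f_0'=1-2\beta f_0$ with $\beta=y'/y=1/r-mr/(1+r^2)$. If $\beta(r)>0$, then $r<1$ and $\beta$ decreases on $(0,r)$. Hence $y(s)\le y(r)e^{-\beta(r)(r-s)}$ for $s<r$, and $2\beta(r)f_0(r)<1$.
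\end{remark}

The next lemma describes the ground states. Put $M_*=\ee^2\|\varphi\|_2^2$ and $Q_0=0$. Inner products are antilinear in the first argument.

\begin{lemma}\label{lQ} (Nonlinear bound states)
Let $0<\ee\le1$ and $0<M\le M_*$. Equation \eqref{stat} has a positive solution $Q_M\in H^1$ of mass $M$, with $\omega>0$ if $M<M_*$. For $M=M_*$ it is $\ee\varphi$, with $\omega=0$. The minimizers of $\EE$ among functions of mass $M$ are exactly the $e^{i\theta}Q_M$. Moreover $\jx\nabla Q_M\in L^2$, and
\begin{equation}\label{Qb}
 Q_M\le\ee\varphi,\qquad \|\jx^2Q_M\|_2\lesssim\sqrt M\lesssim\langle\varphi,Q_M\rangle ,
\end{equation}
with constants independent of $M$ and $\ee$.
\end{lemma}

Our main result is the following.

\begin{theorem}\label{t1} (Soliton resolution)
Let Assumptions \ref{a1} and \ref{a2} hold. There is $\ee_0>0$, depending only on $\varphi$, with the following property. Let $V$ be given by \eqref{V} with $0<\ee\le\ee_0$, and let $u$ solve \eqref{NLS} with any $u_0\in H^1(\RR^3)$. Then there are $M\in[0,M_*]$, $u_+\in H^1(\RR^3)$ and a real function $\theta(t)$ such that
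\[ \big\|u(t)-e^{i\theta(t)}Q_M-e^{it\Delta}u_+\big\|_{H^1}\to0\qquad\text{as } t\to\infty . \]
Furthermore $\MM(u_0)=M+\|u_+\|_2^2$ and $\EE(u_0)=\EE(Q_M)+\|\nabla u_+\|_2^2$.
\end{theorem}

\begin{remark}
The data are arbitrary, but the potential is not: the conjecture remains open for general $V$. The first half of the proof, Lemmas \ref{lfar}--\ref{lcomp}, uses only \eqref{tail}. It shows that $u(t)-e^{it\Delta}u_+$ is precompact in $H^1$ for every smooth real potential with such a tail, radial or not, and with any number of bound states.
\end{remark}

The small data argument of \cite{Koo} divides the forcing term in two. The spatially localized part is estimated in weighted spaces, and the rest in dual Strichartz spaces. A similar division appears in our proof. For large data, however, the localized part is not known to be square integrable in time. We therefore measure it in $L^\infty_t$, with growing weights, and integrate incoming waves from the past and outgoing waves from the future. Let
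\[ L=-\Delta+c|x|^{-2},\qquad D=-i\big(x\cdot\nabla+\tfrac32\big), \]
\[ P(\xi)=(1+e^{-\xi/6})^{-1},\qquad P_\pm=P(\pm D), \]
so that $P_++P_-=1$. The estimate we need is the following.

\begin{theorem}\label{t2} (Weighted dispersive estimates)
Let $c\ge256$, $0\le\gamma\le7/4$ and $4\le p\le8$. For $t>0$,
\[ \big\|\jx^\gamma P_\pm e^{\pm itL}\jx^{-\gamma}g\big\|_p\lesssim t^{-3(\frac12-\frac1p)}\|g\|_{p'} . \]
\end{theorem}

This yields a compact invariant limit set, which we identify by two virial identities averaged over an invariant measure. The first is an exact identity which bounds the mass on the limit set by $M_*$. The second is a time-averaged counterpart of the weighted estimates of \cite{Koo} for the component orthogonal to the bound state.

Several tools are borrowed. The decomposition into incoming and outgoing waves goes back to Enss, Mourre and Perry \cite{Per}. The monotonicity of smooth functions of $D$ is due to Soffer \cite{SofM}, and such decompositions were applied to nonlinear problems in \cite{LS,SoW}. Lemma \ref{lfar} uses Tao's observation \cite{Tao04,Tao07} that late-time limits carry no radiation. Virial weights of superlinear growth were used to bound the trapped mass in \cite{Tao08,LL}.

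Section \ref{s2} contains the linear estimates, including Theorem \ref{t2}. Theorem \ref{t1} is proved in Section \ref{s3}. The appendices contain the proof of Lemma \ref{lQ} and the construction of a virial weight.

\section{Linear estimates}\label{s2}

We first collect the published results that we use. The operator $L$ is essentially self-adjoint on $C_c^\infty(\RR^3\setminus\{0\})$, and its form domain is $H^1$.

\begin{lemma}\label{lknown} (Known estimates)
\begin{enumerate}
\item[(a)] \cite{FFFP} For $2\le q\le\infty$, $\|e^{itL}\|_{L^{q'}\to L^q}\lesssim|t|^{-3(\frac12-\frac1q)}$.
\item[(b)] \cite{KT,BPST} The following hold for $L$, and also for $-\Delta$:
\[ \|e^{-itL}g\|_{L^2_tL^6_x}\lesssim\|g\|_2, \]
\[ \Big\|\int e^{isL}F\,ds\Big\|_2+\Big\|\int_{\pm(t-s)>0}e^{-i(t-s)L}F\,ds\Big\|_{L^2_tL^6_x}\lesssim\|F\|_{L^2_tL^{6/5}_x} . \]
\item[(c)] \cite{Kato,BPST} The operator $|x|^{-1}$ is Kato smooth for both $L$ and $-\Delta$. Hence $e^{-it\Delta}e^{-itL}$ converges strongly on $L^2$ as $t\to\infty$.
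\item[(d)] \cite{Per} For $\chi\in C_c^\infty(0,\infty)$ there is $\delta>0$ such that, for all $n$ and all $t\ge0$,
\[ \|1_{|x|\le\delta t}\,e^{\pm it\Delta}\chi(-\Delta)1_{\pm D>0}\|_{L^2\to L^2}\lesssim_n(1+t)^{-n} . \]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lmono} (Monotonicity)
Let $g(t)=e^{-itL}g$ with $g\in L^2$. For every $b\in\RR$, the function $\langle g(t),P(D-b)g(t)\rangle$ is nondecreasing. Moreover $P_-g(t)\to0$ in $L^2$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
We have $e^{i\tau D}Le^{-i\tau D}=e^{-2\tau}L$, and $L$ is nonnegative with trivial kernel. By the Stone--von Neumann theorem we may represent $L^2(\RR^3)$ as a space of vector-valued $L^2$ functions of $\lambda\in\RR$, with $L=e^\lambda$ and $D=2i\pp_\lambda$. By density we may assume that $g$ is smooth and compactly supported in $\lambda$.

Shifting the contour in the Fourier integral gives $e^{-\lambda/2}P(D-b)e^{\lambda/2}=P(D-b+i)$. Therefore
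\[ \frac d{dt}\langle g,P(D-b)g\rangle=2\Im\langle g,P(D-b)Lg\rangle=2\Im\langle L^{1/2}g,P(D-b+i)L^{1/2}g\rangle . \]
This is nonnegative, since $\Im P(\xi+i)>0$ for real $\xi$.

The $D$-spectral representation of $g(t)$ is a multiple of $\int e^{i\lambda\xi/2-ite^\lambda}g(\lambda)\,d\lambda$. For $\xi\le C$ and large $t$ the phase is nonstationary, so $1_{D\le C}\,g(t)\to0$ for every $C$. This proves the second claim.
\end{proof}

\begin{lemma}\label{lL2} (Weighted $L^2$ estimate)
For $t\ge0$, $\|r^8P_\pm e^{\pm itL}r^{-8}\|_{L^2\to L^2}\lesssim1$.
\end{lemma}

\begin{proof}
Complex conjugation exchanges the two signs, so we treat the sign $+$. It suffices to work on the functions associated with one spherical harmonic, with constants independent of its degree $\ell$. Put $\nu=((\ell+\frac12)^2+c)^{1/2}\ge16$. Then $L=r^{-2}(\nu^2-(iD-1)^2)$, and so
\[ L^4=r^{-8}p(D),\qquad p(\xi)=\prod_{j=0}^3\big(\nu^2-(i\xi-1-2j)^2\big). \]
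On the strip $|\Im\xi|\le8$ we have $|p(\xi)|\sim(\nu+|\xi|)^8$ uniformly in $\nu$. On the same strip, $P$ is holomorphic and $|P(\xi)|\lesssim P(\Re\xi)$.

Let $\mathcal D$ consist of the functions $g$ with $r^\sigma D^ng\in L^2$ for all $n$ and all $|\sigma|\le8$. Since $L^jg$ is $r^{-2j}$ times a polynomial in $D$ applied to $g$, the space $\mathcal D$ lies in the domain of $L^4$. By the Paley--Wiener theorem for the Mellin transform, $P(D)$ and $p(D)^{-1}$ preserve $\mathcal D$.

Take $g_1,g_2\in C_c^\infty(\RR^3\setminus\{0\})$. Then $r^{-8}g_1=L^4p(D)^{-1}g_1$, and
\[ h:=L^4P_+r^8g_2=(pP)(D-8i)\,g_2 . \]
Consequently
\begin{equation}\label{dual}
 |\langle r^{-8}g_1,e^{-itL}P_+r^8g_2\rangle|\lesssim\|g_1\|_2\,\|(\nu+|D|)^{-8}e^{-itL}h\|_2 .
\end{equation}

Define
\[ \Phi(\xi)=\int_0^\infty(\nu+b)^{-17}\big(1-P(\xi-b)\big)\,db . \]
With $\xi_+=\max(\xi,0)$ we have $\Phi(\xi)\sim(\nu+\xi_+)^{-16}$ uniformly in $\nu$. For the lower bound, keep only $b\ge\xi_+$. For the upper bound, split the integral at $b=\xi_+/2$. By Lemma \ref{lmono}, the expectation of $\Phi(D)$ does not increase along the flow. Thus
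\[ \|(\nu+|D|)^{-8}e^{-itL}h\|_2\lesssim\|(\nu+D_+)^{-8}h\|_2\lesssim\|g_2\|_2 , \]
because $(\nu+\xi_+)^{-8}(\nu+|\xi|)^8P(\xi)$ is bounded uniformly in $\nu$. Inserting this in \eqref{dual} gives the adjoint of the required estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The operators $P_\pm$ are bounded on $L^q$ for $1<q<\infty$. Indeed, after multiplication by $r^{3/q}$ they become Fourier multipliers in the variable $\log r$. Their symbols are restrictions of $P(\pm\xi)$ to a line $|\Im\xi|=|3/q-3/2|$, and satisfy the Mikhlin condition. So $T=P_\pm e^{\pm itL}$ obeys the bound of Lemma \ref{lknown}(a) for $2\le q<\infty$.

Let $\vartheta=\gamma/8<2/p$, and define $q<\infty$ by $1/p=\vartheta/2+(1-\vartheta)/q$. Stein interpolation for the family $r^{8z}Tr^{-8z}$, between this bound and Lemma \ref{lL2}, gives
\[ \|r^\gamma Tr^{-\gamma}\|_{L^{p'}\to L^p}\lesssim t^{-3(\frac12-\frac1p)} . \]
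We conclude by adding the unweighted bound, since $\jx^\gamma\lesssim1+r^\gamma$ and $\jx^{-\gamma}\le\min(1,r^{-\gamma})$.
\end{proof}

For an interval $I$ with endpoints $T<T'\le\infty$, define
\[ \KK_IF(t)=-i\int_T^tP_-e^{-i(t-s)L}F(s)\,ds+i\int_t^{T'}P_+e^{-i(t-s)L}F(s)\,ds . \]
Let $Y_\gamma=\jx^{-\gamma}(L^4+L^8)$ and $Z_\gamma=\jx^{-\gamma}(L^{4/3}\cap L^{8/7})$.

\begin{lemma}\label{lK} (Weighted and Strichartz inhomogeneous estimates)
Uniformly in $I$, for $0\le\gamma\le7/4$ and $1\le q\le\infty$,
\[ \|\KK_IF\|_{L^q_tY_\gamma}\lesssim\|F\|_{L^q_tZ_\gamma},\qquad \|\KK_IF\|_{L^2_tL^6_x}\lesssim\|F\|_{L^2_tL^{6/5}_x} . \]
\end{lemma}

\begin{proof}
Use Theorem \ref{t2} with $p=4$ for $|t-s|\le1$ and with $p=8$ for $|t-s|>1$. The kernels $|t|^{-3/4}$ and $|t|^{-9/8}$ are integrable on these sets, so Young's inequality gives the first bound. The second follows from Lemma \ref{lknown}(b) and the boundedness of $P_\pm$ on $L^6$.
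\end{proof}

We turn to virial forms. Let $f(|x|)x/|x|$ be a smooth vector field, and let $\nabla_\perp$ be the tangential gradient. Put
\[ d_f=f'+\frac{2f}r,\qquad \mathfrak h_f(u)=f'|\pp_ru|^2+\frac fr|\nabla_\perp u|^2, \]
\[ B_f(u)=\int2\mathfrak h_f(u)-\big(\tfrac12\Delta d_f+fV_0'\big)|u|^2, \]
\[ N_f(u)^2=\int\frac fr\big(|\nabla u|^2+\jx^{-2}|u|^2\big). \]
Suppose that $w\in C_tH^1$ solves $i\pp_tw=H_0w+|w|^2w+S$ with $S\in C_tL^2$, and that $f$ is constant for large $r$. The standard virial identity then reads
\begin{equation}\label{vir}
 \frac d{dt}\Im\int\bar w\,f\pp_rw=B_f(w)+\frac12\int d_f|w|^4+\Re\int\bar S\,(2f\pp_rw+d_fw).
\end{equation}

Let $k=2m-2$. We call $f$ a \emph{regular weight} if $f'>0$ on $[0,\infty)$ and, for some $C>0$,
\[ (r\pp_r)^j(r^{-k}f-C)=O(1/r)\quad\text{as } r\to\infty,\qquad 0\le j\le3 . \]
By Assumptions \ref{a1} and \ref{a2}, $f_0$ is a regular weight. We will also use versions of cubic growth. Fix a smooth $\Theta$ with $0\le\Theta'\le1$, $\Theta=0$ on $(-\infty,0]$ and $\Theta'=1$ on $[1,\infty)$. For a small $s>0$ chosen below, set
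\[ f^\rho=f\exp\Big(-\frac{k-3}s\,\Theta\big(s\log(r/\rho)\big)\Big),\qquad f^\infty=f . \]
Then $f^\rho=f$ for $r\le\rho$, and $r\langle r\rangle^2\lesssim f^\rho\le f$ uniformly in $\rho\ge1$. For finite $\rho$, $f^\rho$ is a constant multiple of $r^{3-k}f$ for large $r$.

\begin{lemma}\label{lB} (Coercivity of virial forms)
Let $f$ be a regular weight. In each statement below, the norm $N$ of $u$ for the weight in question is assumed finite.
\begin{enumerate}
\item[(a)] With $h=y^{-2}(y^2f)'$ and $\Delta_\varphi h=y^{-2}(y^2h')'$,
\[ B_f(u)=\int2\varphi^2\mathfrak h_f(u/\varphi)-\tfrac12(\Delta_\varphi h)|u|^2 . \]
\item[(b)] There are $s,\rho_0,C$ such that, uniformly for $\rho_0\le\rho\le\infty$, we have $(f^\rho)'\sim f^\rho/r$ and
\[ N_{f^\rho}(u)^2\lesssim B_{f^\rho}(u)+C\|u\|_{L^2(r<\rho_0)}^2 . \]
\item[(c)] If $f=f_0$, there is a finite $\rho\ge\rho_0$ such that $N_{f^\rho}(u)^2\lesssim B_{f^\rho}(u)$ whenever $\langle\varphi,u\rangle=0$.
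\end{enumerate}
\end{lemma}

\begin{proof}
Let $b(r)x/r$ be a smooth vector field with $|b|+r|b'|\lesssim1/r$ at infinity. Completing the square and integrating by parts gives
\begin{equation}\label{sq}
 B_f(u)=\int2f'|\pp_ru+bu|^2+\frac{2f}r|\nabla_\perp u|^2+q|u|^2,
\end{equation}
where
\[ q=2r^{-2}(r^2f'b)'-2f'b^2-\tfrac12\Delta d_f-fV_0',\qquad \Delta d_f=f'''+4f''/r . \]
The same formula holds with $f^\rho$ in place of $f$.

(a) Take $b=-\varphi'/\varphi$. With $\beta=y'/y$ we have $b=1/r-\beta$, $V_0=\beta'+\beta^2$ and $h=f'+2\beta f$. Both $q$ and $-\frac12\Delta_\varphi h$ are then equal to
\[ -\tfrac12f'''-2f''\beta-2f'(\beta'+\beta^2)-f(\beta''+2\beta\beta'). \]

(b) Let $\kappa=r(f^\rho)'/f^\rho$. For large $r$, uniformly in $\rho$,
\[ 3-O(1/r)\le\kappa\le k+O(1/r),\qquad |r\kappa'|+|r^2\kappa''|\lesssim s+1/r . \]
Take $b=\kappa/(2r)$ for $r\ge2$, cut off smoothly to vanish for $r\le1$. Since $V_0'=-2cr^{-3}+O(r^{-4})$, we find
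\[ q=\Big(2c-\tfrac12\kappa(\kappa-2)+O(s+1/r)\Big)\frac{f^\rho}{r^3} . \]
Now $2c-\frac12k(k-2)=4(m-1)>1$. Hence, for small $s$ and large $\rho_0$, we have $q\ge f^\rho/r^3$ on $r\ge\rho_0$. On $r\le\rho_0$ the coefficients do not depend on $\rho\ge\rho_0$. So, after adding $C1_{r<\rho_0}|u|^2$, the integrand in \eqref{sq} is pointwise comparable to that of $N_{f^\rho}(u)^2$.

(c) If the claim fails, there are $\rho_n\to\infty$ and $u_n\perp\varphi$ with $N_{f^{\rho_n}}(u_n)=1$ and $B_{f^{\rho_n}}(u_n)\le1/n$. The sequence is bounded in $H^1$, so a subsequence converges weakly in $H^1$ and strongly in $L^2_{loc}$ to some $u\perp\varphi$. By (b), $u\ne0$.

On any fixed ball, the nonnegative integrand constructed in (b) has coefficients independent of $n$ for large $n$. Lower semicontinuity therefore gives $N_f(u)\le1$ and $B_f(u)\le0$. But $h=1$ for $f=f_0$, so (a) shows that $u/\varphi$ is constant. This contradicts $0\ne u\perp\varphi$.
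\end{proof}

The last lemma of this section adapts the weight to the standing wave $\ee\varphi$. It is proved in Appendix \ref{appB}.

\begin{lemma}\label{lweight} (Corrected weight)
For small $\ee>0$ there is a regular weight $f_\ee$ such that $h=y^{-2}(y^2f_\ee)'$ satisfies $|h|\lesssim\jx^2$ and
\begin{equation}\label{heq}
 -\Delta_\varphi h+2\ee^2\varphi^2h=c_\ee,\qquad c_\ee=\frac{2\ee^2\int\varphi^4h}{\int\varphi^2}>0 .
\end{equation}
\end{lemma}

\section{Proof of the main theorem}\label{s3}

Fix a solution $u$. In Lemmas \ref{lfar}--\ref{lcomp}, constants may depend on $u$. We use three standard facts; see \cite{Caz}.
\begin{itemize}
\item The norms of $u$ in $L^2_tW^{1,6}_x$ and $L^8_tL^{12}_x$ on unit time intervals are uniformly bounded.
\item Weak solutions in $L^\infty_tH^1$ are unique. Consequently the flow is sequentially weakly continuous on $H^1$.
\item For $V=0$, every $H^1$ solution $U$ scatters: $e^{-it\Delta}U(t)$ converges in $H^1$ as $t\to\pm\infty$ \cite{GV}.
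\end{itemize}

\begin{lemma}\label{lfar} (Smallness at spatial infinity)
For every $\tau>0$ there are $R$ and $T$ such that $\|u(t)\|_{L^4(r>R)}\le\tau$ for all $t\ge T$.
\end{lemma}

\begin{proof}
Suppose not. Summing the Sobolev inequality over unit cubes, we find $t_n\to\infty$ and $|x_n|\to\infty$ such that the $L^4$ norm of $u(t_n)$ on the unit cube centered at $x_n$ is bounded below. Put $u_n(t,x)=u(t+t_n,x+x_n)$. A subsequence converges, locally uniformly in $t$, in $L^4_{loc}$ and weakly in $H^1$. Its limit $U$ solves \eqref{NLS} with $V=0$, and $U(0)\ne0$. Hence $U_-=\lim_{t\to-\infty}e^{-it\Delta}U(t)$ is not zero, by conservation of mass.

On the other hand, $Vu+|u|^2u$ is bounded in $L^1_x$, because $V\in L^2$. For a Schwartz function $g$ and $1\le\ell\le t_n$, Duhamel's formula on $[-t_n,-\ell]$ and the free dispersive estimate give
\[ |\langle e^{-i\ell\Delta}g,u_n(-\ell)\rangle|\le|\langle e^{-it_n\Delta}g,u_0(\cdot+x_n)\rangle|+C_g\int_\ell^\infty s^{-3/2}\,ds . \]
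The first term on the right tends to zero, as one sees by approximating $u_0$ in $L^2$ by integrable functions. Letting $n\to\infty$ and then $\ell\to\infty$, we get $U_-=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lsplit} (Localized and dispersive parts)
For some $T$ we can write $u=u_1+u_2$ on $[T,\infty)$, with
\[ \jx^{5/4}u_1\in L^\infty_tL^4_x,\qquad u_2\in L^2_tL^6_x . \]
Moreover, there is $u_+\in H^1$ such that $e^{-it\Delta}u(t)\rightharpoonup u_+$ in $H^1$ and
\begin{equation}\label{tight}
 \lim_{\rho\to\infty}\limsup_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{L^2(r>\rho)}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $0$ for $r\le R$ and to $1$ for $r\ge2R$. Then $v=\chi u$ solves
\[ i\pp_tv=Lv+Wv+G, \]
\[ W=1_{r>R}\big(V-cr^{-2}+|u|^2\big),\qquad G=2\nabla\chi\cdot\nabla u+(\Delta\chi)u . \]
Set $\gamma=7/4$. The term $G$ is bounded in $L^2$ and has fixed compact support, so $G\in L^\infty_tZ_\gamma$.

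By \eqref{tail}, Lemma \ref{lfar} and conservation of mass, we can choose $R$ and $T$ so that $W$ is as small as we wish in $L^\infty([T,\infty);L^{4/3}\cap L^2)$. By H\"older's inequality, multiplication by $W$ then has small norm from $Y_\gamma$ to $Z_\gamma$, from $Y_0$ to $Z_0$, and from $L^6$ to $L^{6/5}$. By Lemma \ref{lK}, we may assume that $\KK_IW$ has norm at most $1/2$ on each of
\[ L^\infty(I;Y_\gamma),\qquad L^2(I;Y_0),\qquad L^2(I;L^6), \]
for every $I=[T,T']$.

Apply $P_-$ to Duhamel's formula from $T$, apply $P_+$ to Duhamel's formula from $T'$, and add. This gives
\begin{equation}\label{two}
 v=v_I+\KK_I(Wv+G),\qquad v_I=P_-e^{-i(t-T)L}v(T)+P_+e^{-i(t-T')L}v(T').
\end{equation}
By Lemma \ref{lknown}(b), $v_I$ is bounded in $L^2_tL^6_x$ uniformly in $T'$. Hence
\[ v_1=(1-\KK_IW)^{-1}\KK_IG,\qquad v_2=(1-\KK_IW)^{-1}v_I \]
are bounded in $L^\infty(I;Y_\gamma)$ and $L^2(I;L^6)$ respectively, uniformly in $T'$. Both $v$ and $v_1+v_2$ solve \eqref{two} in $L^2(I;Y_0)$, so they are equal.

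Taking weak-$*$ limits along a sequence $T'\to\infty$, we obtain $v=v_1+v_2$ on $[T,\infty)$ with the same bounds. Since $Y_\gamma\subset\jx^{-5/4}L^4$, the first claim holds with $u_1=(1-\chi)u+v_1$ and $u_2=v_2$.

Next put $F_1=G+Wv_1\in L^\infty_tZ_\gamma$ and $F_2=Wv_2\in L^2_tL^{6/5}_x$. Let $v_+$ be a weak $L^2$ limit of $e^{iT'L}v(T')$ along a sequence $T'\to\infty$. Passing to the limit in \eqref{two}, we get
\begin{align*}
 v(t)-e^{-itL}v_+={}&\KK_{[T,\infty)}F_1(t)+iP_+\int_t^\infty e^{-i(t-s)L}F_2\,ds\\
 &+P_-e^{-itL}\Big(e^{iTL}v(T)-v_+-i\int_T^te^{isL}F_2\,ds\Big).
\end{align*}
The first term is bounded in $Y_\gamma\subset\jx^{-1/2}L^2$. The second tends to zero in $L^2$ by Lemma \ref{lknown}(b). The expression in parentheses converges in $L^2$, so the third term tends to zero by Lemma \ref{lmono}.

By Lemma \ref{lknown}(c), $e^{-itL}v_+-e^{it\Delta}u_+\to0$ in $L^2$ for some $u_+\in L^2$. This proves \eqref{tight}. Since free waves tend to zero in $L^2_{loc}$, \eqref{tight} implies $e^{-it\Delta}u(t)\rightharpoonup u_+$ in $L^2$. As $u$ is bounded in $H^1$, it follows that $u_+\in H^1$ and that the weak convergence holds in $H^1$.
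\end{proof}

\begin{lemma}\label{lcomp} (Compactness)
The set $\{u(t)-e^{it\Delta}u_+:t\ge0\}$ is precompact in $H^1$.
\end{lemma}

\begin{proof}
Let $\Pi_N$ be the Littlewood--Paley projections, and let $\Pi_{>N}=\sum_{N'>N}\Pi_{N'}$. By \eqref{tight} and Rellich's theorem, it suffices to show that
\begin{equation}\label{hf}
 \lim_{N\to\infty}\sup_{t\ge T}\|\Pi_{>N}\nabla u(t)\|_2=0 .
\end{equation}

The gradient $g=\nabla u$ solves $i\pp_tg=-\Delta g+F$ with $F=\nabla(Vu+|u|^2u)$. Let $\Omega=\{(t,x):|u|\le2|u_2|\}$. Put $F_2=1_\Omega\nabla(|u|^2u)$ and $F_1=F-F_2$. Then
\[ \|F_2(t)\|_{6/5}\lesssim\|u_2(t)\|_6\|u(t)\|_6\|\nabla u(t)\|_2, \]
so $F_2\in L^2_tL^{6/5}_x$. Outside $\Omega$ we have $|u|\le2|u_1|$, and hence
\[ \|\jx^{5/4}F_1(t)\|_2\lesssim1+\|\jx^{5/4}u_1(t)\|_4\|u(t)\|_{12}\|\nabla u(t)\|_6 . \]
Thus $\jx^{5/4}F_1$ is bounded in $L^{8/5}_tL^2_x$ on unit time intervals, uniformly.

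With $E_\pm=1_{\pm D>0}$, for $T\le t\le T'$ we have
\begin{align*}
 \Pi_{>N}g(t)={}&E_-\Pi_{>N}\Big(e^{i(t-T)\Delta}g(T)-i\int_T^te^{i(t-s)\Delta}F\,ds\Big)\\
 &+E_+\Pi_{>N}\Big(e^{i(t-T')\Delta}g(T')+i\int_t^{T'}e^{i(t-s)\Delta}F\,ds\Big).
\end{align*}
The projections $E_\pm$ commute with dilations. So rescaling Lemma \ref{lknown}(d) and taking adjoints gives
\[ \|E_\pm\Pi_Ne^{\mp i\tau\Delta}\jx^{-5/4}\|_{L^2\to L^2}\lesssim\langle N\tau\rangle^{-5/4}\qquad(\tau\ge0,\ N\ge1). \]
By H\"older's inequality on unit intervals, the contribution of $F_1$ is at most
\[ C\sum_{N'>N}\sum_{j\ge0}\|\langle N'\tau\rangle^{-5/4}\|_{L^{8/3}(j,j+1)}\lesssim N^{-3/8} . \]
By Lemma \ref{lknown}(b), the integrals $\int_{t_1}^{t_2}e^{-is\Delta}F_2\,ds$, $T\le t_1\le t_2\le\infty$, form a compact subset of $L^2$. So the contribution of $F_2$ tends to zero as $N\to\infty$, uniformly in $t$ and $T'$.

Finally, $e^{-iT'\Delta}g(T')\rightharpoonup\nabla u_+$ as $T'\to\infty$. Therefore
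\[ \|\Pi_{>N}g(t)\|_2\le\|\Pi_{>N}g(T)\|_2+\|\Pi_{>N}\nabla u_+\|_2+o(1), \]
where $o(1)\to0$ as $N\to\infty$, uniformly in $t$. This proves \eqref{hf}.
\end{proof}

Let $K$ be the set of $H^1$ limit points of $u(t)-e^{it\Delta}u_+$ as $t\to\infty$. It is nonempty and compact. It is also the set of weak limit points of $u(t)$, so weak continuity of the flow makes it invariant under \eqref{NLS}. The free wave tends to zero weakly in $H^1$ and strongly in $L^4$. Hence the conservation laws decouple, and every $v\in K$ satisfies
\begin{equation}\label{cons}
 \MM(v)=M:=\MM(u_0)-\|u_+\|_2^2,\qquad \EE(v)=\EE(u_0)-\|\nabla u_+\|_2^2 .
\end{equation}
By the Krylov--Bogolyubov theorem, $K$ carries an invariant probability measure $\mu$.

\begin{lemma}\label{lmass} (Sharp bound on the trapped mass)
For small $\ee$ we have $M\le M_*$ and $\int\|\jx\nabla v\|_2^2\,d\mu(v)<\infty$. If $M=M_*$, then $\mu$-almost every $v$ is of the form $e^{i\theta}\ee\varphi$.
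\end{lemma}

\begin{proof}
Solutions of \eqref{NLS} satisfy \eqref{vir} with $S=-\ee^2\varphi^2w$. After an integration by parts, the right side of \eqref{vir} becomes
\[ G_f(v)=B_f(v)+\int\tfrac12d_f|v|^4+\ee^2f(\varphi^2)'|v|^2 . \]
If $f$ is constant for large $r$, then $G_f$ is the time derivative of a bounded function on $K$. Invariance of $\mu$ gives
\begin{equation}\label{avg}
 \int G_f\,d\mu=0 .
\end{equation}
We extend \eqref{avg} in two steps.

First let $f=f_\ee^\rho$, with $\rho_0\le\rho<\infty$. Choose a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\begin{equation}\label{trunc}
 f_{(n)}(r)=\int_0^rf'(\sigma)\chi(\sigma/n)\,d\sigma .
\end{equation}
In $G_{f_{(n)}}$, the gradient terms and the quartic term are nonnegative and increase with $n$. Since $f$ has cubic growth, the coefficient of $|v|^2$ is bounded uniformly in $n$, and it converges pointwise. By monotone and dominated convergence, \eqref{avg} holds for $f_\ee^\rho$, with all terms integrable. In particular $\int\|\jx\nabla v\|_2^2\,d\mu<\infty$.

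Next, $|f_\ee^\rho(\varphi^2)'|\lesssim1$ uniformly in $\rho$. So \eqref{avg} and Lemma \ref{lB}(b) give
\[ \int\Big(N_{f_\ee^\rho}(v)^2+\int\frac{f_\ee^\rho}r|v|^4\Big)d\mu\le CM, \]
with $C$ independent of $\rho$. By Fatou's lemma the same bound holds for $\rho=\infty$. Dominated convergence now extends \eqref{avg} to $f=f_\ee$.

For $f=f_\ee$ we have $d_f\varphi^2+f(\varphi^2)'=h\varphi^2$. Multiplying by $\varphi^2$ and integrating by parts gives $\int d_f\varphi^4=2\int h\varphi^4$. Therefore
\begin{align*}
 \int\tfrac12d_f|v|^4+\ee^2f(\varphi^2)'|v|^2={}&\frac12\int d_f\big(|v|^2-\ee^2\varphi^2\big)^2\\
 &+\ee^2\int h\varphi^2|v|^2-\ee^4\int h\varphi^4 .
\end{align*}
Adding Lemma \ref{lB}(a) and using \eqref{heq}, we obtain the exact identity
\[ G_f(v)=2\int\varphi^2\mathfrak h_f(v/\varphi)+\frac12\int d_f\big(|v|^2-\ee^2\varphi^2\big)^2+\frac{c_\ee}2(M-M_*). \]
The first two terms are nonnegative, and the sum has mean zero. Hence $M\le M_*$. If $M=M_*$, both terms vanish almost everywhere, so $v/\varphi$ is a constant of modulus $\ee$.
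\end{proof}

\begin{lemma}\label{lrigid} (Rigidity below the maximal mass)
If $\ee$ is small and $0<M<M_*$, then $\mu$-almost every $v$ is of the form $e^{i\theta}Q_M$.
\end{lemma}

\begin{proof}
In this proof, constants depend only on $\varphi$. Write $Q=Q_M$, and decompose $v\in K$ as
\[ v=\lambda Q+w,\qquad \lambda=\frac{\langle\varphi,v\rangle}{\langle\varphi,Q\rangle},\qquad \langle\varphi,w\rangle=0 . \]
By \eqref{Qb}, $|\lambda|\lesssim1$ and $\|w\|_2\lesssim\sqrt M\lesssim\ee$. Since $v$ and $Q$ have the same mass,
\begin{equation}\label{lam}
 \big||\lambda|^2-1\big|\lesssim M^{-1/2}\|w\|_2 .
\end{equation}

Along the flow on $K$, equations \eqref{NLS} and \eqref{stat} give
\[ i\pp_tw=H_0w+|w|^2w+S,\qquad S=S_1-(i\dot\lambda+\omega\lambda)Q, \]
where $S_1=-\ee^2\varphi^2w+|v|^2v-|w|^2w-\lambda Q^3$. Using $Q\le\ee\varphi$, we have
\[ |S_1|\lesssim\ee^2\varphi^2|w|+\ee\varphi|w|^2+\big||\lambda|^2-1\big|\,\ee^2\varphi^2Q . \]
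Together with \eqref{lam}, this shows that $\|\jx^2S_1\|_2\lesssim\ee(\|w\|_2+\|w\|_4^2)$.

Pairing the equation for $w$ with $\varphi$, and using $H_0\varphi=0$, we get
\[ (i\dot\lambda+\omega\lambda)\langle\varphi,Q\rangle=\langle\varphi,|w|^2w+S_1\rangle . \]
Here $|\langle\varphi,|w|^2w\rangle|\lesssim\|w\|_2\|w\|_4^2\lesssim\ee\|w\|_4^2$. Since $\|\jx^2Q\|_2\lesssim\langle\varphi,Q\rangle$, it follows that
\begin{equation}\label{Sb}
 \|\jx^2S\|_2\lesssim\ee\big(\|w\|_2+\|w\|_4^2\big).
\end{equation}

Let $f=f_0^\rho$ be the weight of Lemma \ref{lB}(c), which does not depend on $\ee$. Then
\[ d_f\sim\jx^2,\qquad N_f(w)\sim\|\jx\nabla w\|_2+\|w\|_2 . \]
By Lemmas \ref{lQ} and \ref{lmass}, $N_f(w)^2$ is $\mu$-integrable. Apply \eqref{vir} with the weights \eqref{trunc}, integrate against $\mu$, and let $n\to\infty$. Monotone convergence applies to the positive terms and dominated convergence to the others. We obtain
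\[ \int\Big(B_f(w)+\frac12\int d_f|w|^4\Big)d\mu\lesssim\int\|\jx^2S\|_2\,N_f(w)\,d\mu . \]
By Lemma \ref{lB}(c) and \eqref{Sb},
\[ \int\big(N_f(w)^2+\|w\|_4^4\big)\,d\mu\lesssim\ee\int\big(N_f(w)^2+\|w\|_4^4\big)\,d\mu<\infty . \]
For small $\ee$ this forces $w=0$ almost everywhere. Then $|\lambda|=1$ by \eqref{lam}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Choose $\ee_0\le1$ so that Lemmas \ref{lweight} and \ref{lrigid} apply. This choice depends only on $\varphi$. By Lemma \ref{lmass}, $0\le M\le M_*$.

If $M=0$, then $K=\{0\}$. Otherwise Lemmas \ref{lmass} and \ref{lrigid} show that $K$ contains some $e^{i\theta}Q_M$. By \eqref{cons}, every element of $K$ then has mass $M$ and energy $\EE(Q_M)$. By Lemma \ref{lQ}, it follows that
\[ K\subset\{e^{i\theta}Q_M:\theta\in\RR\}. \]
By Lemma \ref{lcomp}, the $H^1$ distance from $u(t)-e^{it\Delta}u_+$ to $K$ tends to zero. This is the asserted decomposition. The identities for the mass and energy are \eqref{cons}.
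\end{proof}

\appendix

\section{Nonlinear bound states}

We prove Lemma \ref{lQ}. Let $Q\in H^1$ be a positive solution of \eqref{stat}. The ground state representation of $-\Delta+V+Q^2+\omega$ gives, for all $v\in H^1$,
\begin{equation}\label{gs}
 (\EE+\omega\MM)(v)-(\EE+\omega\MM)(Q)=\int Q^2|\nabla(v/Q)|^2+\frac12\int\big(|v|^2-Q^2\big)^2 .
\end{equation}
Thus the $e^{i\theta}Q$ are exactly the minimizers of $\EE$ at mass $\MM(Q)$. If $\omega=0$, they are exactly the minimizers of $\EE$ on all of $H^1$. This applies to $Q=\ee\varphi$, which solves \eqref{stat} with $\omega=0$.

\medskip\noindent\textit{Existence.} Let $0<M<M_*$, and minimize $\EE$ on $\{\MM\le M\}$. Minimizing sequences are bounded in $H^1$, and $\int V|v|^2$ is weakly continuous. So there is a minimizer $Q\ge0$. It is not zero, because
\[ \EE(\tau\varphi)=\big(\tfrac12\tau^4-\ee^2\tau^2\big)\|\varphi\|_4^4<0\qquad\text{for small } \tau>0 . \]
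It solves \eqref{stat} with some $\omega\ge0$, and it is positive by the maximum principle. If $\omega=0$, then $Q=\ee\varphi$ by \eqref{gs}, which is impossible since $M<M_*$. Hence $\omega>0$, and the constraint is attained: $\MM(Q)=M$.

\medskip\noindent\textit{Bounds.} Apply \eqref{gs} with reference solution $\ee\varphi$. It shows that $\min(Q,\ee\varphi)$ has strictly smaller energy than $Q$ unless $Q\le\ee\varphi$. Its mass is at most $M$, so $Q\le\ee\varphi$.

Let $\zeta=\jx^3$. Multiply \eqref{stat} by $\zeta^2Q$, using a cutoff which can be removed because $Q\le\ee\varphi$. This gives
\[ \int|\nabla(\zeta Q)|^2+\big(V-9\jx^{-2}\big)\zeta^2Q^2\le0 . \]
Outside a fixed ball, $V\ge10\jx^{-2}$. Therefore
\[ \|\nabla(\zeta Q)\|_2^2+\|\jx^2Q\|_2^2\lesssim M . \]
In particular $\jx\nabla Q\in L^2$ and $\|Q\|_6\lesssim\sqrt M$, and at least half of the mass of $Q$ lies in a fixed ball $B$. By H\"older's inequality,
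\[ M/2\le\|Q\|_{L^1(B)}^{4/5}\|Q\|_6^{6/5}. \]
Hence $\langle\varphi,Q\rangle\gtrsim\|Q\|_{L^1(B)}\gtrsim\sqrt M$. \qed

\section{Construction of the corrected weight}\label{appB}

We prove Lemma \ref{lweight}. For a bounded continuous radial function $F$, put
\[ [F]=\frac{\int_0^\infty y^2F}{\int_0^\infty y^2},\qquad \mathcal GF(r)=\int_0^ry(\sigma)^{-2}\int_\sigma^\infty y^2\big(F-[F]\big)\,d\sigma'\,d\sigma . \]
Then $-\Delta_\varphi\mathcal GF=F-[F]$. Moreover $|(\mathcal GF)'|\lesssim r\|F\|_\infty$. For large $r$ this follows from $\int_r^\infty y^2\lesssim ry^2$. For small $r$ we use that the inner integral equals $-\int_0^\sigma y^2(F-[F])$.

For small $\ee$, the equation
\[ h=1-2\ee^2\,\mathcal G(\varphi^2h) \]
can therefore be solved by contraction in $\jx^2L^\infty$. The solution satisfies \eqref{heq}, and $h=1+O(\ee^2\jx^2)$. In particular $c_\ee>0$. By elliptic regularity $h$ is smooth on $\RR^3$, and the equation gives $|rh'|+|r^2h''|\lesssim\jx^2$.

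Define $f_\ee=y^{-2}\int_0^ry^2h$. Since $\int_0^\infty y^2\langle r\rangle^2\,dr<\infty$, we have $f_\ee=(1+O(\ee^2))f_0$. From $f_\ee'=h-2f_\ee y'/y$ and $|y'/y|\lesssim1/r$ we obtain
\[ |f_\ee'-f_0'|\lesssim\ee^2\big(\langle r\rangle^2+f_0/r\big). \]
By Assumption \ref{a2} and the behavior of $f_0$ at infinity, $f_0'\sim f_0/r\sim\langle r\rangle^{k-1}$. Hence $f_\ee'>0$ for small $\ee$.

Finally,
\[ f_\ee=y^{-2}\int_0^\infty y^2h-y^{-2}\int_r^\infty y^2h . \]
The first term is a positive multiple of $r^k(1+O(1/r))$, and the second is $O(r^3)$. These bounds persist under three applications of $r\pp_r$. So $f_\ee$ is a regular weight. \qed

\begin{thebibliography}{99}
\bibitem{BPST} N. Burq, F. Planchon, J. Stalker, A. S. Tahvildar-Zadeh, Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential, J. Funct. Anal. 203 (2003).
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
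\bibitem{CM} S. Cuccagna, M. Maeda, On small energy stabilization in the NLS with a trapping potential, Anal. PDE 8 (2015).
\bibitem{FFFP} L. Fanelli, V. Felli, M. Fontelos, A. Primo, Time decay of scaling critical electromagnetic Schr\"odinger flows, Comm. Math. Phys. 324 (2013).
\bibitem{GV} J. Ginibre, G. Velo, Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations, J. Math. Pures Appl. 64 (1985).
\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves, Int. Math. Res. Not. (2004).
\bibitem{JLX} H. Jia, B. Liu, G. Xu, Long time dynamics of defocusing energy critical $3+1$ dimensional wave equation with potential in the radial case, Comm. Math. Phys. 339 (2015).
\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966).
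\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{Koo} E. Koo, Asymptotic stability of small solitary waves for nonlinear Schr\"odinger equations with electromagnetic potential in $\RR^3$, arXiv preprint (2010).
\bibitem{LL} E. Lenzmann, M. Lewin, Dynamical ionization bounds for atoms, Anal. PDE 6 (2013).
\bibitem{LS} B. Liu, A. Soffer, The large time asymptotics of nonlinear multichannel Schr\"odinger equations, arXiv preprint.
\bibitem{Nak} K. Nakanishi, Global dynamics below excited solitons for the nonlinear Schr\"odinger equation with a potential, J. Math. Soc. Japan 69 (2017).
\bibitem{Per} P. Perry, Mellin transforms and scattering theory I. Short range potentials, Duke Math. J. 47 (1980).
\bibitem{SofICM} A. Soffer, Soliton dynamics and scattering, Proc. ICM Madrid, Vol. III (2006).
\bibitem{SofM} A. Soffer, Monotonic local decay estimates, arXiv preprint (2011).
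\bibitem{SW} A. Soffer, M. I. Weinstein, Multichannel nonlinear scattering for nonintegrable equations, Comm. Math. Phys. 133 (1990).
\bibitem{SoW} A. Soffer, X. Wu, Soliton resolution for nonlinear Schr\"odinger type equations in the radial case, arXiv preprint (2023).
\bibitem{Tao04} T. Tao, On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation, Dyn. Partial Differ. Equ. 1 (2004).
\bibitem{Tao07} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007).
\bibitem{Tao08} T. Tao, A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential, Dyn. Partial Differ. Equ. 5 (2008).
\end{thebibliography}

\end{document}
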